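# n points and n circles have at most $n^{4/3+o(1)}$ incidences

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $m$ points and $n$ circles of arbitrary radii in the plane have $O_\varepsilon(m^\varepsilon(m^{2/3}n^{2/3}+m^{1/2}n^{5/6}+m)+n)$ incidences. This is optimal up to $\varepsilon$ whenever $m\ge n$. For $m=n$ it replaces the Aronov–Sharir exponent $15/11$ by the conjectured exponent $4/3$. The bound also holds over $\mathbb C$, for plane sections of a smooth quadric. The proof uses the product formula in a number field.

## 1. Introduction

A long-standing conjecture says that $m$ points and $n$ circles in $\mathbb R^2$ obey the Szemerédi–Trotter bound $O(m^{2/3}n^{2/3}+m+n)$, up to subpolynomial factors. Inverting an extremal point–line configuration shows that this would be best possible.

Clarkson et al. [4] proved the bound $O(m^{3/5}n^{4/5}+m+n)$. Work of Aronov and Sharir [2], Agarwal et al. [1], Marcus and Tardos [8], and Janzer, Janzer, Methuku and Nagy [7] improved this to
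$$O(m^{2/3}n^{2/3}+m^{6/11}n^{9/11}+m+n).$$
This matches the conjecture for $m\ge n^{5/4}$, and gives $n^{15/11}$ for $m=n$. Sharir and Solomon [10] obtained the same exponents for planes and points on an algebraic surface in $\mathbb R^3$. For complex curves with three degrees of freedom, the known bound is $O_\varepsilon(m^{3/5+\varepsilon}n^{4/5}+m+n)$, due to Sheffer, Szabó and Zahl [11].

The improvements over $\mathbb R$ come from cutting circles into about $n^{3/2}$ pseudo-segments. A very recent preprint [17] reduces the number of cuts. I have not seen its full text and do not quote its exponent. In general, a bound of $n^a$ cuts gives, by the standard argument, the incidence exponent $\frac43+\frac{a-4/3}{9a-8}$ for $m=n$, and necessarily $a\ge4/3$ [14]. We prove the incidence bound that the best conceivable value $a=4/3$ would give. We also prove it over $\mathbb C$, where cutting is unavailable.

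**Theorem 1.** For every $\varepsilon>0$, the number of incidences between $m$ points and $n$ circles in $\mathbb R^2$ is
$$O_\varepsilon\big(m^\varepsilon(m^{2/3}n^{2/3}+m^{1/2}n^{5/6}+m)+n\big).\tag{1}$$
In particular, the maximum for $n$ points and $n$ circles is $n^{4/3+o(1)}$.

From now on, a *point* is an element $p=(z(p),w(p))$ of $\mathbb P^1(\mathbb C)^2$, and a *curve* is the graph of a Möbius transformation. Two curves share at most two points. Distinct points of a curve differ in both coordinates.

**Theorem 2.** The bound (1) holds for $m$ points and $n$ curves. For $k\ge3$, the number of curves containing at least $k$ of $m$ given points is
$$O_\varepsilon\Big(m^\varepsilon\Big(\frac{m^3}{k^6}+\frac{m^2}{k^3}+\frac mk\Big)\Big).$$

Theorem 1 follows, since in the coordinates $z=x+iy$, $w=x-iy$ a circle is the curve $(z-a)(w-\bar a)=R^2$. There are two other immediate consequences.

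* A smooth quadric in $\mathbb P^3(\mathbb C)$ is $\mathbb P^1\times\mathbb P^1$, and its plane sections are curves or pairs of lines. So (1) bounds the point–plane incidences that do not come from lines in the quadric. This improves the quadric theorem of [10] for projectively smooth quadrics.
* For $A\subset\mathbb C$ of size $a$ and $k\ge3$, at most $O_\varepsilon(a^{6+\varepsilon}/k^6+a^{4+\varepsilon}/k^3)$ Möbius maps send $k$ or more elements of $A$ into $A$. In place of $k^6$, Solymosi and Tardos [12] had $k^5$ over $\mathbb C$, and [10] had essentially $k^{11/2}$ over $\mathbb R$.

We do not settle the conjecture for $n^{1/3}<m<n$, and we do not treat singular quadrics. Our constants are ineffective.

### The main inequality

A *configuration* $G$ is a finite nonempty bipartite graph between a set of points and a set of curves. Every edge must be an incidence, but not every incidence need be an edge. We require minimum point degree $r(G)\ge1$ and minimum curve degree $k(G)\ge3$. Let $\lambda(p,q)$ be the number of common neighbours of $p\ne q$. Define $X(G)$ and the *defect* $D(G)$ by
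$$X(G)=\sum_{p\ne q}\lambda(p,q)^2,\qquad D(G)=\min\Big\{r(G),\ \frac{k(G)^3r(G)^2}{X(G)}\Big\}.$$

**Theorem 3.** Every configuration with $m$ points has $D(G)=O_\varepsilon(m^\varepsilon)$.

To prove this, we realize a smallest counterexample over a number field, with nearly minimal height. The product formula prescribes how close two coordinates are, summed over all places. If this closeness came from balls containing few of the points, one such ball would contain a smaller counterexample (Section 6). So it comes from balls containing many points. This forces equidistribution, which in turn forces cross-ratios to have too small a height (Section 7).

The idea of reading the product formula through overlaps of cells, and playing it against an extremal configuration, is one I recall from OpenAI's work on pinned distances [9]. No result of that work is used. The positivity arguments are modelled on equidistribution of points of small height [3, 5].

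## 2. Combinatorial tools

**Peeling.** Let $a,b>0$. A bipartite graph on $P\cup\Gamma$ with at least $a|P|+b|\Gamma|>0$ edges has a nonempty subgraph with point degrees at least $a$ and curve degrees at least $b$. To find it, repeatedly delete vertices of smaller degree.

**Regularization.** A configuration with $m$ points and $e$ edges has a nonempty subgraph with point degrees in $[r/L,r]$ and curve degrees in $[k/L,k]$. Here $L=O(\log^2m)$, $e\le Lmr$, and $r,k$ are the original degrees of some point and some curve.

Indeed, all degrees are at most $m^2$. Choose dyadic degree classes $P',\Gamma'$ joined by at least $4e/L$ edges, and let $r,k$ be their largest degrees. Then $r|P'|+k|\Gamma'|\le4e$, and we peel.

The next lemma is essentially in [11]. We include the argument because we need it for subgraphs of the incidence graph.

**Lemma 4.** Suppose a graph of incidences between $m$ points and $N$ curves has $\lambda(p,q)\le b$ for all $p\neq q$. Then it has $O_{b,\varepsilon}(m^{2/3+\varepsilon}N^{2/3}+m+N)$ edges.

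*Proof.* We prove the bound $C_1m^{2/3+\varepsilon}N^{2/3}+C_2(m+N)$ by induction on $m$. Cauchy–Schwarz gives the bounds $O_b(m\sqrt N+N)$ and $O(N\sqrt m+m)$. These settle the cases $N\ge m^2$ and $m\ge N^2$, and determine $C_2$. Otherwise $m+N\le2m^{2/3}N^{2/3}$.

Change coordinates so that the points lie in $\mathbb C^2=\mathbb R^4$. For a large constant $d$, polynomial partitioning [6] gives a nonzero real polynomial $f$ of degree at most $d$ such that each of the $O(d^4)$ components of $\{f\ne0\}$ has $O(m/d^4)$ points. A curve is rationally parametrized by $z\in\mathbb R^2$, so it meets $O(d^2)$ components. By induction and Hölder's inequality, these components contribute at most
$$O(d^{-4\varepsilon})C_1m^{2/3+\varepsilon}N^{2/3}+O(d^2)C_2(m+N).$$

Assign each point $p$ with $f(p)=0$ to a partial derivative $f_1$ of $f$, possibly of order zero, with $f_1(p)=0$ and $\nabla f_1(p)\ne0$. Near $p$, each tangent space of $\{f_1=0\}$ contains a unique complex line, which varies smoothly. A curve inside this hypersurface is tangent to these lines. By uniqueness for ordinary differential equations, at most one such curve passes through $p$. These curves account for at most $m$ edges in total.

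Fix $f_1$. Every other curve meets $\{f_1=0\}$ in a semialgebraic set of dimension at most one and bounded complexity. After a generic projection to $\mathbb R^2$, each such set consists of $O_d(1)$ points and arcs, and two of the sets meet $O_d(1)$ times. Join consecutive neighbours of each curve along its arcs. The resulting multigraph has multiplicity $O_{b,d}(1)$ and $O_d(N^2)$ crossings. The crossing lemma, as in [13], bounds the remaining incidences by $O_{b,d}(m^{2/3}N^{2/3}+m+N)$.

Choosing $d$ and then $C_1$ large closes the induction. ∎

## 3. Theorem 3 implies Theorem 2

Let $N$ be the number of curves containing at least $k$ of the points, and let $m$ be large. Since $N\le m^3$, we may assume $k\ge m^\varepsilon$, rescaling $\varepsilon$ at the end. Keep exactly $k$ incidences on each curve and regularize. We get $Nk\le Lmr$, and a subgraph with degrees in $[r/L,r]$ and $[k/L,k]$. Let it have $e$ edges. We may assume $r\ge m^\varepsilon$.

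Call $(p,q)$ *heavy* if $\lambda(p,q)>2\sqrt r$. For fixed $p$, the sets of common neighbours of $p$ and $q$ lie in a set of size at most $r$, and any two of them share at most one curve. By inclusion–exclusion, fewer than $\sqrt r$ of them are heavy, and the heavy ones have total size at most $2r$. So at most $2Le$ paths $p,\gamma,q$ have heavy ends.

Keep each edge with probability $1/(4L)$, and delete an edge from each surviving path with heavy ends. For some outcome at least $e/(8L)$ edges remain. Peeling gives a configuration with degrees at least $r/(16L^2)$ and $k/(16L^2)$, in which $\lambda\le2\sqrt r$. Theorem 3, applied with $\varepsilon/2$, gives $k^3r^2\le m^\varepsilon X$.

Fix $p$ and move it to $(\infty,\infty)$. Its neighbours become at most $r$ lines in $\mathbb C^2$. By the complex Szemerédi–Trotter theorem [15, 16], $O(r^2/j^3)$ points lie on at least $j$ of them, for $2\le j\le2\sqrt r$. Also $\sum_q\lambda(p,q)\le rk$. Splitting at $j=2+\sqrt{r/k}$ gives
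$$\sum_q\lambda(p,q)^2=O(jrk+r^2/j)=O(rk+r^{3/2}k^{1/2}).$$
Hence $r=O(m^{1+\varepsilon}/k^2+m^{2+2\varepsilon}/k^5)$, and $N\le Lmr/k$ has the claimed size. Summing $2k\min(n,N)$ over dyadic $k$ gives (1). ∎

The rest of the paper proves Theorem 3.

## 4. Heights and cells

Let $F$ be a number field. For each place $v$, let $|\cdot|_v$ extend the usual absolute value on $\mathbb Q_v$, and put $n_v=[F_v:\mathbb Q_v]/[F:\mathbb Q]$. Let $\iota_v$ be $1$ at infinite places and $0$ at finite ones, so that $\sum n_v\iota_v=1$. For a real function $f$ on places, put $\|f\|_1=\sum n_v|f_v|$.

For $u\in F^\times$, the product formula says $\sum n_v\log|u|_v=0$. The Weil height is therefore $h(u)=\frac12\|\log|u|\|_1$. We put $h(0)=h(\infty)=0$. The height of a curve is the projective height of its matrix.

Use the maximum norm at finite places and the Euclidean norm at infinite ones. For $x,y\in\mathbb P^1(F)$, put
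$$\operatorname{dist}_v(x,y)=\frac{|\det(x,y)|_v}{\|x\|_v\|y\|_v},\qquad d_v=-\log\operatorname{dist}_v,$$
$$[x,x';y,y']_v=d_v(x,y)-d_v(x,y')-d_v(x',y)+d_v(x',y').$$
Set the bracket to $0$ if $\{x,x'\}$ meets $\{y,y'\}$. Otherwise it equals
$$-\log\left|\frac{(x-y)(x'-y')}{(x-y')(x'-y)}\right|_v.$$
So it is Möbius invariant, and its $\|\cdot\|_1$-norm is twice the height of this cross-ratio.

We now define *cells* at $v$, each carrying a radius $\rho$, and a measure $\omega_v$ on them.

* At a finite place, the cells of radius $\rho\in(0,1)$ are the distinct closed balls of that radius for the ultrametric $\operatorname{dist}_v$. The measure is counting measure for each $\rho$, integrated against $d\rho/\rho$.
* At an infinite place, $\operatorname{dist}_v$ is Euclidean distance on a sphere of diameter $1$ in $\mathbb R^3$. The cells are the balls $B(a,\rho)\subset\mathbb R^3$ that do not contain the whole sphere. The measure is $da\,d\rho/(\rho\operatorname{vol}B(0,\rho))$.

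Put $\omega=\sum n_v\omega_v$.

**Lemma 5.** There are absolute constants $c_0$ and $c_1>0$ such that the following hold for distinct $x,y,x',y'$.

(a) $\omega_v\{C: x,y\in C\}=d_v(x,y)+c_0\iota_v$.

(b) For $T\ge0$, the cells at $v$ of radius at least $e^{-T}$ containing $x$ have measure at most $T+O(\iota_v)$.

(c) $\omega_v\{C:x,y\in C,\ x',y'\notin C\}\le|[x,x';y,y']_v|+O(\iota_v)$.

(d) Among any five distinct elements of $\mathbb P^1(F)$, some four have a cross-ratio of height at least $c_1$.

*Proof.* At finite places, (a) and (b) are immediate. At an infinite place put $\alpha=\operatorname{dist}_v(x,y)$. Among balls of radius $\rho$ containing $x$, the proportion containing $y$ is $f(\alpha/\rho)$, where $f(s)=1-O(s)$ and $f(s)=0$ for $s\ge2$. So the balls of radius at most $R$ containing both have measure $\log(R/\alpha)+\text{const}+o(1)$ as $R\to\infty$. Those containing the sphere have measure
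$$\int_{1/2}^R\Big(1-\frac1{2\rho}\Big)^3\frac{d\rho}\rho=\log R+\text{const}+o(1).$$
Subtracting proves (a), and (b) follows in the same way.

For (c), at any place put $\alpha=\operatorname{dist}_v(x,y)$, and let $\beta\le\beta'$ be the distances from $x$ to $x'$ and $y'$, in some order. Integrating over radii bounds the measure by $\log^+(\beta/\alpha)+O(\iota_v)$. If $\beta>2^{\iota_v}\alpha$, then $\operatorname{dist}_v(x',y)\ge2^{-\iota_v}\operatorname{dist}_v(x',x)$ and $\operatorname{dist}_v(x',y')\le2^{\iota_v}\beta'$. So the bracket is at least $\log(\beta/\alpha)-\iota_v\log4$.

For (d), no five distinct complex numbers $0,1,\infty,x,y$ have all cross-ratios of modulus $1$. That would force $\{x,y\}=\{e^{\pm i\pi/3}\}$, and then $|(x-y)/x|=\sqrt3$. By compactness, at each infinite place the absolute values of the brackets have sum bounded below by a positive constant. Now sum over the infinite places. ∎

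By (a) and the product formula,
$$\omega\{C:x,y\in C\}=\hat h(x)+\hat h(y)\qquad(x\ne y),\tag{2}$$
where $\hat h(x)=\sum n_v\log\|x\|_v+c_0/2=h(x)+O(1)$.

We also need a quantitative form of Bilu's argument [3]. For $y\ne y'$ in $F^\times$, put
$$\ell_v(y,y')=\log|y-y'|_v-\tfrac12\log|yy'|_v,$$
and put $\ell(y,y)=0$.

**Lemma 6.** Let $y,y'$ be independent and identically distributed in a finite subset of $F^\times$. For $0<\tau<1/2$, put
$$\beta=\tau+\tau^{-1}\mathbb E\,h(y/y')+\Pr(y=y')\log(1/\tau).$$
Then $\mathbb E_y\|\mathbb E_{y'}\ell(y,y')\|_1=O\big(\beta+\sqrt{\beta\log(1/\tau)}\big)$.

*Proof.* Let $u=y/y'$. At finite places put $\kappa_v=0$. At an infinite place let $\theta,\theta'$ be the arguments of $y,y'$, and put $\kappa_v=\log|1-(1-\tau)e^{i(\theta-\theta')}|$. Expanding the logarithm and applying Cauchy–Schwarz gives
$$\mathbb E\kappa_v=-\sum_{j\ge1}\frac{(1-\tau)^j}{j}|\mathbb Ee^{ij\theta}|^2\le0,\qquad|\mathbb E_{y'}\kappa_v|\le\sqrt{|\mathbb E\kappa_v|\log(1/\tau)}.$$

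For $y\ne y'$ we claim that $\ell_v-\kappa_v\le O(\tau\iota_v+|\log|u|_v|/\tau)$. By symmetry assume $|u|_v\le1$, so that $\ell_v=\log|1-u|_v+\frac12|\log|u|_v|$. The finite case is clear. The infinite case follows from
$$|1-u|_v\le|1-e^{i(\theta-\theta')}|+|\log|u|_v|,\qquad e^{2\kappa_v}=\tau^2+(1-\tau)|1-e^{i(\theta-\theta')}|^2.$$

Hence $\mathbb E\|(\ell-\kappa)_+\|_1=O(\beta)$. Since $\sum n_v\ell_v=0$ and $\mathbb E\kappa_v\le0$,
$$\mathbb E\|(\ell-\kappa)_-\|_1+\|\mathbb E\kappa\|_1=\mathbb E\|(\ell-\kappa)_+\|_1=O(\beta).$$
Write $\ell=(\ell-\kappa)+\kappa$ and use Cauchy–Schwarz over the infinite places. ∎

## 5. A minimal counterexample

Suppose Theorem 3 is false. Write $m(G)$ for the number of points of $G$. Then
$$A=\liminf_{D(G)\to\infty}\frac{\log m(G)}{\log D(G)}$$
is finite. Choose a sequence of configurations with defect $K\to\infty$ and $K^{A+o(1)}$ points. All asymptotics refer to this sequence. We write $a\lesssim b$ for $a\le K^{o(1)}b$, and $a\approx b$ if both directions hold. A quantity is *negligible* if it is $O(K^{-c})$ for some fixed $c>0$.

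Realizing a given graph as a configuration is a system of polynomial equations and inequations over $\mathbb Q$. By the Nullstellensatz we may assume that everything is defined over a number field $F$, which varies along the sequence. No constant will depend on $F$.

Cauchy–Schwarz gives $X(G)\ge r(G)^2(k(G)-1)^2$, so $D(G)\le4k(G)$. Put $\Lambda=\exp\sqrt{\log K}$. Regularization gives a subgraph $G_0$ with point degrees in $[r/\Lambda,r]$ and curve degrees in $[k/\Lambda,k]$, where
$$r\ge K,\qquad k\ge K/4,\qquad X(G_0)\le k^3r^2/K.\tag{3}$$

Call a nonempty subgraph of $G_0$ *$j$-thick* if its point and curve degrees are at least $r/\Lambda^j$ and $k/\Lambda^j$. A $5$-thick subgraph has defect $\gtrsim K$. By the definition of $A$, it has $K^{A+o(1)}$ points.

Give each point volume $r$ and each curve volume $k$. Since $G_0$ has volume $K^{O(1)}$, every chain $U_0\subseteq U_1\subseteq\cdots$ of nonempty vertex sets satisfies
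$$\operatorname{vol}U_{i+1}\le\Lambda\operatorname{vol}U_i\quad\text{for some }i=O(\sqrt{\log K}).\tag{4}$$

The *height* of a subgraph is the largest height of a cross-ratio of four distinct $z$-coordinates, or four distinct $w$-coordinates, of its points. Let $t$ be the least height of a $5$-thick subgraph. By Lemma 5(d), $t\ge c_1$.

**Lemma 7.** After Möbius changes of $z$ and $w$, there is a $3$-thick subgraph $G$ whose coordinates and curves all have height at most $H$, where $1\le H\lesssim t$.

*Proof.* Take a $5$-thick subgraph of height $t$, with vertex set $U_0$. Move three of its $z$-coordinates to $0,1,\infty$, and do the same for $w$. All its coordinates then have height at most $t$.

Form $U_{i+1}$ by adding to $U_i$ every vertex of $G_0$ with at least three neighbours in $U_i$. A curve is recovered from three of its points by linear algebra. A point on two curves is recovered by solving a quadratic equation. So heights in $U_i$ are at most $C^{i+1}(t+1)$ for an absolute constant $C$. For $i$ as in (4), this is $\lesssim t$.

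At least $\operatorname{vol}U_i/(2\Lambda)$ edges meet $U_i$. At most $2|V(G_0)|\lesssim K^{A-1}r$ of them leave $U_{i+1}$, whereas $\operatorname{vol}U_i\gtrsim K^Ar$. So $U_{i+1}$ spans at least $\operatorname{vol}U_i/(3\Lambda)\ge\operatorname{vol}U_{i+1}/\Lambda^3$ edges. Now peel. ∎

Fix this $G$. Let it have point set $P$, with $m$ points, $N$ curves and $I$ edges. Since $X(G)\ge\sum\lambda(p,q)\approx Ik$, (3) gives
$$I\approx mr\approx Nk,\qquad m\lesssim k^2r/K.\tag{5}$$
The definition of $A$ also gives the following minimality property.

**(M)** For each fixed $\delta>0$ there is a fixed $\eta\in(0,1/10)$ such that, for large $K$, every configuration with at most $mK^{-\delta}$ points has defect at most $K^{1-2\eta}$.

## 6. Small cells are negligible

We work with the coordinate $z$. Everything applies equally to $w$. Regard a cell $C$ also as the set $\{p\in P:z(p)\in C\}$. Given $\delta>0$, call it *small* if $|C|\le mK^{-\delta}$, and *large* otherwise.

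For $S\subseteq P$, let $k_\gamma(S)$ be the number of neighbours of $\gamma$ in $S$, and put
$$Y(S)=\sum_{p\ne q\in S}\lambda(p,q)=\sum_\gamma k_\gamma(S)(k_\gamma(S)-1),\qquad X(S)=\sum_{p\ne q\in S}\lambda(p,q)^2.$$

**Proposition 8.** For each fixed $\delta>0$, the quantity $\frac1{HkI}\int_{\rm small}Y(C)\,d\omega$ is negligible.

*Proof.* Take $\eta$ from (M), and put $\zeta=\eta/100$. We estimate the contribution of each pair $(C,\gamma)$ to the integral. By (2), the cells containing two given points with different $z$-coordinates have measure $O(H)$.

**Step 1: an inequality for small sets.** Let $|S|\le mK^{-\delta}$ and $Y(S)>0$. Let $N(S)$ be the number of curves with a neighbour in $S$. We claim that
$$Y(S)^2\lesssim K^{1-2\eta}X(S)\,|S|N(S)/r.\tag{6}$$

Choose a dyadic $j\ge2$ such that the number $N_j$ of curves with $j\le k_\gamma(S)<2j$ satisfies $N_jj^2\gtrsim Y(S)$. Then
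$$N(S)\gtrsim|S|r/j\qquad\text{and}\qquad N(S)\gtrsim jr.\tag{7}$$
The first bound is Cauchy–Schwarz, since $\sum k_\gamma(S)\approx|S|r$ and $\sum k_\gamma(S)^2\lesssim j\sum k_\gamma(S)$. For the second, take $j$ points of $S$ on one curve. Each has $\gtrsim r$ other neighbours, and any other curve contains at most two of them.

If $j<K^{1/2}$, then (6) follows from $Y(S)^2\le|S|^2X(S)$ and the first bound in (7). Otherwise, peel the graph between $S$ and the $N_j$ curves. This gives a configuration with minimum degrees $k'\ge j/2$ and $r'\gtrsim Y(S)/(j|S|)$. By (M), either $r'\le K^{1-2\eta}$ or $k'^3r'^2\le K^{1-2\eta}X(S)$. Thus
$$Y(S)\lesssim K^{1-2\eta}j|S|\qquad\text{or}\qquad Y(S)^2\lesssim K^{1-2\eta}X(S)|S|^2/j.$$
In the first case use $Y(S)\le X(S)$ and the second bound in (7). In the second case use the first bound. This proves (6).

**Step 2: deep cells.** Let $\gamma$ have matrix $M$, and put $L_v(\gamma)=\|M\|_v^2/|\det M|_v\ge1$, using the operator norm. Then $\gamma$ is $L_v(\gamma)$-Lipschitz for $\operatorname{dist}_v$, and $\sum n_v\log L_v(\gamma)=O(H)$. A cell at $v$ of radius $\rho$ is *deep for $\gamma$* if $\rho\le4^{-\iota_v}L_v(\gamma)^{-2}$. Two points of $\gamma$ in such a cell have $w$-distance at most $\sqrt\rho$.

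For each small cell $C$ at $v$ of radius $\rho\le1$, cover the $w$-line by sets of diameter at most $4^{\iota_v}\sqrt\rho$ with bounded overlap, so that every pair at distance at most $\sqrt\rho$ lies in one of them. At finite places use the balls of radius $\sqrt\rho$. At infinite places use balls of radius $2\sqrt\rho$ about a maximal $\sqrt\rho$-separated set. The resulting subsets of $C$ are called *boxes*, and they inherit the measure $\omega$. The contribution of deep pairs is at most $\int_{\rm boxes}Y(S)$. Also $\int_{\rm boxes}X(S)=O(HX(G))$.

Suppose $p=(z,w)$ does not lie on $\gamma$. Put
$$\Delta_v=\frac{|\det(Mz,w)|_v}{\|M\|_v\|z\|_v\|w\|_v}\in(0,1].$$
The product formula gives $\sum n_v\log(1/\Delta_v)=O(H)$. If a box contains $p$ and a point of $\gamma$, then bilinearity gives $\Delta_v\le e^{O(\iota_v)}\sqrt\rho$. By Lemma 5(b), such boxes have total measure $O(H)$.

Let $Z(S)$ count the pairs $(p,\gamma)$ such that $p\in S$, $p\notin\gamma$, and $\gamma$ has a neighbour in $S$. We have shown that $\int_{\rm boxes}Z(S)=O(HmN)$.

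If $|S|\ge3$, at most one curve contains more than $5|S|/6$ points of $S$, so $Z(S)\gtrsim|S|N(S)$. The same bound holds for $S=\{p,q\}$, unless more than half of the neighbours of $p$ pass through $q$. Each $p$ has at most two such exceptional $q$, because at most one curve passes through three given points. So the exceptional boxes contribute $O(Hmr)\lesssim HI$ to $\int Y(S)$.

By (6), Cauchy–Schwarz, (3) and (5), the other boxes contribute
$$\lesssim H\big(K^{1-2\eta}X(G)\,mN/r\big)^{1/2}\lesssim K^{-\eta}HkI.$$

**Step 3: other cells containing little of the curve.** By Lemma 5(b), for each edge $(p,\gamma)$ the cells that contain $p$ and are not deep for $\gamma$ have measure $O(H)$. So the non-deep pairs with $k_\gamma(C)<kK^{-\zeta}$ contribute $O(K^{-\zeta}HkI)$.

**Step 4: cells containing much of the curve.** For a small cell $C$, let $\Gamma_C=\{\gamma:k_\gamma(C)\ge kK^{-\zeta}\}$. Obtain $C^\circ$ from $C$ by removing the points with one most frequent $z$-coordinate. Each curve loses at most one neighbour. Also $|C^\circ|^2$ is at most the number of ordered pairs in $C$ with different $z$-coordinates, so $\int|C^\circ|^2d\omega=O(Hm^2)$.

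Call an edge between $C^\circ$ and $\Gamma_C$ *high* if its point has at least $K^{1-\eta}$ neighbours in $\Gamma_C$, and *low* otherwise. Let $e^+(C)$ and $e^-(C)$ count these edges. The contribution of $\Gamma_C$ to $Y(C)$ is at most $2k(e^++e^-)$. So it suffices to show that $\int_{e^+>e^-}e^+/(HI)$ and $\int e^-/(HI)$ are negligible.

If $e^+>e^-$, peeling the high edges gives minimum degrees
$$k'\ge kK^{-\zeta}/8,\qquad r'\ge\tfrac12\max\{K^{1-\eta},\,e^+/|C^\circ|\}.$$
As $r'>K^{1-2\eta}$, (M) gives $k'^3r'^2\le K^{1-2\eta}X(C)$. By Cauchy–Schwarz,
$$\int_{e^+>e^-}e^+\,d\omega\lesssim Hm\big(K^{1-2\eta+3\zeta}X(G)/k^3\big)^{1/2}\lesssim K^{-\eta+3\zeta/2}HI.$$

For the low edges, put $\Theta=K^{1-\eta/2}$. Counting pairs of neighbours of $\gamma$ shows that $\omega\{C:\gamma\in\Gamma_C\}=O(HK^{2\zeta})$. Let each $\gamma$ independently choose at most one such cell, according to the subprobability measure $\omega/(H\Theta)$, and keep only its low edges for that cell.

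The resulting graph has $\int e^-d\omega/(H\Theta)$ edges and $O(NK^{2\zeta}/\Theta)$ non-isolated curves in expectation. The number of common neighbours of two points is a sum of independent indicators with mean $O(K^{1-\eta}/\Theta)=O(K^{-\eta/2})$. It is at least $b$ with probability $O_b(K^{-b\eta/2})$. So for a large fixed $b$, Lemma 4 applies outside an event of probability at most $1/I$. Taking expectations and using concavity,
$$\frac1{HI}\int e^-d\omega\lesssim K^{2\zeta}\Big(\Big(\frac{\Theta m^2N^2}{I^3}\Big)^{1/3}+\frac\Theta r+\frac1k\Big).$$
By (5), $m^2N^2/I^3\approx m/(rk^2)\lesssim1/K$. So the right side is $\lesssim K^{2\zeta-\eta/6}$, which is negligible. ∎

## 7. The contradiction

### A random path

Choose $q\in P$ with probability proportional to its degree. Choose independent uniform neighbours $\gamma,g$ of $q$. Then choose a uniform neighbour $p$ of $\gamma$ and a uniform neighbour $x$ of $g$. This gives a walk
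$$p-\gamma-q-g-x.$$
Write $\nu_\gamma$ for the uniform measure on the neighbours of $\gamma$. Given $\gamma$, the points $p,q$ are independent samples of $\nu_\gamma$. The same holds for $x,q$ given $g$.

Let $\sigma$ be the conditional law of $q$ given $(p,g)$. Let $q',q''$ be further independent samples of $\sigma$.

We claim that $\Pr(q=q')\lesssim K^{-1/2}$. For $p\ne q$ we have $\Pr(p,q,g)\lesssim\lambda(p,q)/(Irk)$, and this probability vanishes unless $g$ is adjacent to $q$. The pairs $(p,g)$ of probability below $K^{-1/2}/(mN)$ have total probability at most $K^{-1/2}$. Therefore
$$\Pr(q=q')=\sum_{p,q,g}\frac{\Pr(p,q,g)^2}{\Pr(p,g)}\lesssim\frac1k+K^{-1/2}+K^{1/2}mN\frac{rX(G)}{(Irk)^2}\lesssim K^{-1/2}.$$

Also $\Pr(p\in g)\lesssim1/r+1/k$. Call an outcome *degenerate* if $p\in g$, or if two of $p,x,q,q',q''$ share a coordinate. We use the same word for coincidences among boundedly many independent samples of $\nu_\gamma$. Degenerate outcomes have probability $\lesssim K^{-1/2}$.

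### A Hilbert space

Fix one coordinate, say $z$, and a constant $0<\delta\le1/10$. Points with a common $z$-coordinate have disjoint neighbourhoods, so there are $\lesssim N/r\lesssim m/K$ of them. Hence most pairs in a large cell have different $z$-coordinates. By (2), the large cells have total measure $O(HK^{2\delta})$.

Let $\Phi(p)\in L^2(\omega/H)$ be the indicator of the set of large cells containing $p$. Then $\|\Phi(p)\|=O(K^\delta)$. Decreasing $\delta$ removes cells, so it can only decrease the norm of a linear combination of these vectors. Define
$$s(p,q)=\frac{\hat h(z(p))+\hat h(z(q))}H-\langle\Phi(p),\Phi(q)\rangle.$$
If $z(p)\ne z(q)$, then by (2) this is the $\omega/H$-measure of the small cells containing both points, so it is nonnegative. In all cases $|s|=O(K^{2\delta})$. Thus degenerate outcomes contribute negligibly to the expectations below. By Proposition 8, $\mathbb E|s(p,q)|=\mathbb E|s(x,q)|$ is negligible for each fixed $\delta$.

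Extend $\Phi$ linearly and $s$ bilinearly to probability measures. Then
$$\|\Phi(\alpha)-\Phi(\beta)\|^2+s(\alpha,\alpha)+s(\beta,\beta)=2s(\alpha,\beta).\tag{8}$$

Let $\langle\Psi,\Psi'\rangle_\bullet$ be the function $v\mapsto H^{-1}\int\Psi\Psi'\,d\omega_v$ on places. Its $\|\cdot\|_1$-norm is at most $\|\Psi\|\|\Psi'\|$. For points with distinct $z$-coordinates, Lemma 5(a) gives
$$\Big\|\tfrac1H[p_1,p_2;p_3,p_4]^z-\langle\Phi(p_1)-\Phi(p_2),\Phi(p_3)-\Phi(p_4)\rangle_\bullet\Big\|_1\le\sum_{i\le2<j}s(p_i,p_j).\tag{9}$$
The superscript indicates which coordinate is used. For random functions on places, write $U\simeq V$ if $\mathbb E\|U-V\|_1$ is negligible. This relation is preserved by conditional expectation.

### Step 1: equidistribution

Apply (8) to $\sigma,\nu_g$ and take expectations. The right side is $2\mathbb Es(q,x)$, and $s\ge0$ outside degenerate outcomes. So both $\mathbb E|s(q,q')|$ and $\mathbb E\|\Phi(\sigma)-\Phi(\nu_g)\|^2$ are negligible. Using this at $\delta=1/10$, and then monotonicity, we get one constant $c_2>0$ such that
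$$\mathbb E\|\Phi(\sigma)-\Phi(\nu_g)\|=O(K^{-c_2})\qquad\text{for all }\delta\le1/10.$$

Since $x$ and $q$ have the same law,
$$\mathbb Es(p,x)-\mathbb Es(p,q)=\mathbb E\langle\Phi(p),\Phi(\sigma)-\Phi(\nu_g)\rangle=O(K^{\delta-c_2}).$$
So $\mathbb Es(\nu_\gamma,\nu_g)=\mathbb Es(p,x)$ is negligible at $\delta=\min(1/10,c_2/2)$. Apply (8) to $\nu_\gamma,\nu_g$, and use monotonicity again. We obtain $\delta_0\in(0,1/10]$ and $c_3>0$ such that, for both coordinates and all $\delta\le\delta_0$,
$$\mathbb E\|\Phi(\sigma)-\Phi(\nu_g)\|+\mathbb E\|\Phi(\nu_\gamma)-\Phi(\nu_g)\|=O(K^{-c_3}).$$

For Steps 2 and 3, fix $\delta=\min(\delta_0,c_3/2)$. In a product $\langle\cdot,\cdot\rangle_\bullet$ with a vector of norm $O(K^\delta)$, we may then interchange $\Phi(\sigma)$, $\Phi(\nu_g)$ and $\Phi(\nu_\gamma)$ at negligible cost.

### Step 2: one cross-ratio has small height

In this step only, let $\Phi=(\Phi^z,\Phi^w)$ comprise both coordinates, and put
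$$B(\Psi_1,\Psi_2)=\langle\Psi_1^z,\Psi_2^z\rangle_\bullet-\langle\Psi_1^w,\Psi_2^w\rangle_\bullet.$$
Four points of a curve have the same bracket in $z$ as in $w$. Apply (9) to four independent samples of $\nu_\gamma$, and average over the second and fourth. This gives
$$B\big(\Phi(p)-\Phi(\nu_\gamma),\Phi(q)-\Phi(\nu_\gamma)\big)\simeq0.$$
The same holds with $(x,g)$ in place of $(p,\gamma)$. By Step 1, therefore,
$$B\big(\Phi(p_1)-\Phi(\nu_g),\Phi(p_2)-\Phi(\nu_g)\big)\simeq0$$
for $p_1\in\{p,x\}$ and $p_2=q$. It also holds for $p_2=q'$, since $(p,g,x,q')$ and $(p,g,x,q)$ have the same law.

The alternating sum of these four relations is $B(\Phi(p)-\Phi(x),\Phi(q)-\Phi(q'))\simeq0$. By (9),
$$\tfrac1H\big([p,x;q,q']^z-[p,x;q,q']^w\big)\simeq0.\tag{10}$$

Suppose $p\notin g$. Then $a=z(p)$ and $b=g^{-1}(w(p))$ are distinct. Choose a Möbius map over $F$, depending only on $(p,g)$, that sends $a$ to $0$ and $b$ to $\infty$. Let $y,y',y''$ be the images of $z(q),z(q'),z(q'')$. They lie in $F^\times$, because each point in the support of $\sigma$ differs from $p$ and lies on a common curve with it. When $p\in g$, put $y=y'=y''=1$.

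Apply $g^{-1}$ to the entries of the $w$-bracket in (10). Outside degenerate outcomes, the difference of the two brackets becomes
$$[a,b;z(q),z(q')]=-\log|y/y'|.$$
In all cases $h(y/y')=O(H)$. Hence $\mathbb E\,h(y/y')=O(HK^{-c})$ for some $c>0$.

### Step 3: cross-ratios on a typical curve have small height

Apply Lemma 6 conditionally on $(p,g)$, with $\tau=K^{-c/2}$. Using $H\ge1$, $\Pr(y=y')\lesssim K^{-1/2}$ and Jensen's inequality, we get $H^{-1}\mathbb E_{y''}\ell(y,y'')\simeq0$.

Outside degenerate outcomes, Möbius invariance gives
$$[p,q'';q,q']^z=\ell(y,y'')-\ell(y',y'')-\tfrac12\log|y/y'|.$$
Each term always has norm $O(H)$. Divide by $H$, average over $q'$ and $q''$, and use (9). The result is
$$\langle\Phi(p)-\Phi(\sigma),\Phi(q)-\Phi(\sigma)\rangle_\bullet\simeq0.$$

By Step 1 we may replace $\sigma$ by $\nu_\gamma$. The relation then concerns two independent samples of $\nu_\gamma$. For four such samples, an alternating sum and (9) give
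$$\tfrac1H[p_1,p_2;p_3,p_4]^z=\tfrac1H[p_1,p_2;p_3,p_4]^w\simeq0.\tag{11}$$
Applying Lemma 5(d) to five samples, we conclude from (11) that $1/H$ is negligible.

### Step 4: a thick subgraph of smaller height

Work with either coordinate, and write $\theta=\nu_\gamma(C)$. By Lemma 5(c), (11), and the negligibility of $1/H$,
$$\mathbb E\,\frac1H\int_{\rm large}\theta^2(1-\theta)^2\,d\omega=O(K^{-c_4})$$
for some $c_4>0$. This holds at $\delta=1/10$, and hence for every smaller $\delta$. Now take $\delta=\min(1/10,c_4/4)$. By Cauchy–Schwarz,
$$\mathbb E\|\Phi(p)-\Phi(\nu_\gamma)\|^2=\mathbb E\,\frac1H\int_{\rm large}\theta(1-\theta)\,d\omega=O(K^{\delta-c_4/2}),$$
which is negligible.

Put $\psi(p)=s(p,p)/2$. For all points $p_1,p_2$,
$$s(p_1,p_2)=\psi(p_1)+\psi(p_2)+\tfrac12\|\Phi(p_1)-\Phi(p_2)\|^2.\tag{12}$$
So $\mathbb E|\psi(p_1)+\psi(p_2)|$ is negligible for independent samples of $\nu_\gamma$. With three samples, $2\psi(p_1)$ is a signed sum of three such pair sums. Hence $\mathbb E|\psi(p)|$ is negligible.

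The pair $(p,\gamma)$ is a uniform edge of $G$. By Markov's inequality, there is $c_5>0$ such that at least half of the edges satisfy
$$|\psi(p)|+\|\Phi(p)-\Phi(\nu_\gamma)\|\le K^{-c_5}$$
in both coordinates. Peel these edges to obtain a graph with degrees at least $r/(4\Lambda^3)$ and $k/(4\Lambda^3)$.

In this graph, let $U_i$ be the ball of radius $i$ about some vertex, and choose $i$ as in (4). Then $U_{i+1}$ spans at least $\operatorname{vol}U_i/(8\Lambda^3)\ge\operatorname{vol}U_{i+1}/\Lambda^5$ edges. So it contains a $5$-thick subgraph $G'$.

Any two points of $G'$ satisfy $\|\Phi(p_1)-\Phi(p_2)\|=O(K^{-c_5}\sqrt{\log K})$. By (12), they also satisfy $s(p_1,p_2)=O(K^{-c_5})$. By (9), in both coordinates, $G'$ has height $O(HK^{-c_5})$.

Since $H\lesssim t$, this height is less than $t$ for large $K$. That contradicts the definition of $t$, and proves Theorem 3. Theorems 1 and 2 follow. ∎

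## References

1. P. Agarwal, E. Nevo, J. Pach, R. Pinchasi, M. Sharir, S. Smorodinsky, Lenses in arrangements of pseudo-circles and their applications, *J. ACM* 51 (2004).
2. B. Aronov, M. Sharir, Cutting circles into pseudo-segments and improved bounds for incidences, *Discrete Comput. Geom.* 28 (2002).
3. Yu. Bilu, Limit distribution of small points on algebraic tori, *Duke Math. J.* 89 (1997).
4. K. Clarkson, H. Edelsbrunner, L. Guibas, M. Sharir, E. Welzl, Combinatorial complexity bounds for arrangements of curves and spheres, *Discrete Comput. Geom.* 5 (1990).
5. C. Favre, J. Rivera-Letelier, Équidistribution quantitative des points de petite hauteur sur la droite projective, *Math. Ann.* 335 (2006).
6. L. Guth, N. H. Katz, On the Erdős distinct distances problem in the plane, *Ann. of Math.* 181 (2015).
7. B. Janzer, O. Janzer, A. Methuku, G. Nagy, Tight bounds for intersection-reverse sequences, edge-ordered graphs and applications, arXiv preprint (2024).
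8. A. Marcus, G. Tardos, Intersection reverse sequences and geometric applications, *J. Combin. Theory Ser. A* 113 (2006).
9. OpenAI, The weak pinned planar distance theorem, manuscript (2026). Cited from memory.
10. M. Sharir, N. Solomon, Incidences between points on a variety and planes in $\mathbb R^3$, arXiv preprint (2016).
11. A. Sheffer, E. Szabó, J. Zahl, Point-curve incidences in the complex plane, *Combinatorica* 38 (2018); arXiv:1502.07003.
12. J. Solymosi, G. Tardos, On the number of $k$-rich transformations, *Proc. 23rd Sympos. Comput. Geom.* (2007).
13. L. Székely, Crossing numbers and hard Erdős problems in discrete geometry, *Combin. Probab. Comput.* 6 (1997).
14. H. Tamaki, T. Tokuyama, How to cut pseudoparabolas into segments, *Discrete Comput. Geom.* 19 (1998).
15. C. D. Tóth, The Szemerédi–Trotter theorem in the complex plane, *Combinatorica* 35 (2015).
16. J. Zahl, A Szemerédi–Trotter type theorem in $\mathbb R^4$, *Discrete Comput. Geom.* 54 (2015).
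17. *Cutting circles and parabolas into fewer pseudosegments*, arXiv:2612.08300 (2026).
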